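\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Lbar}{\overline{\Lambda}}
\newcommand{\Sha}{\mathrm{Sha}}
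\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Kato's main conjecture for elliptic curves at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kim and Nakamura gave a numerical criterion for Kato's main conjecture at odd primes of additive reduction. We treat the prime $2$, with no hypothesis on the curve. We prove the integral main conjecture for every elliptic curve over $\Q$, equivariantly over the cyclotomic $\Z_2$-extension of any real abelian field of $2$-power degree. The numerical input is replaced by the recent $2$-primary Birch and Swinnerton-Dyer formula over $\Q$ in rank zero. We deduce the same formula over all of these fields in analytic rank zero. The normalization of Kato's classes is specified in the appendix.
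\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
This article extends the main theorem of Kim and Nakamura \cite{KN} to the prime $p=2$ and removes all of its hypotheses there.

They consider an elliptic curve $E/\Q$ with additive, potentially good reduction at $p>7$, and they deduce Kato's main conjecture from the non-vanishing of one Kurihara number. They assume that the mod $p$ representation is surjective, and that $p$ is prime to the Manin constant, to the Tamagawa numbers and to the bad Euler factors.

For $p\geq5$ and surjective mod $p$ representation, the criterion became an equivalence in work of Kim \cite{Kim} and of Castella--Sano \cite{CS}, who allow arbitrary Tamagawa numbers. See also \cite{KS} for good odd primes. Chi--Liu--Nie \cite{CLN} proved Manin's conjecture, which disposes of the condition on the Manin constant. Fouquet--Wan \cite{FoW} proved the main conjecture at odd primes of any reduction type under conditions on $E[p]$.

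All these results on the main conjecture need $p$ odd. For $p=2$, Kato \cite{Kato} proved one divisibility after inverting $2$, up to a local term. For CM curves the equality is known after inverting $2$ \cite{BT}. Here we prove the integral equality for every $E$. Additive reduction turns out to be the convenient case, and we reduce all the other cases to it.

\subsection{Working assumptions and zeta elements}
Let $E/\Q$ be any elliptic curve, $N$ its conductor, $\sum a_nq^n$ its newform and $\omega_E$ a N\'eron differential. We write
\begin{itemize}
\item $\cL$ for the period lattice of $\omega_E$, and $w_E$ for a generator of $\cL\cap i\R$;
\item $\Omega_E=\int_{E(\R)}|\omega_E|$, and $c_\infty$ for the number of components of $E(\R)$;
\item $T=\cL\otimes\Z_2$ for the Tate module, $\iota$ for complex conjugation, and $T^-=T^{\iota=-1}=\Z_2w_E$.
\end{itemize}
For both shapes of $\cL$ one has
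\begin{equation}\label{eq:periods}
2\,\mathrm{Re}(\cL)=\Z\,\Omega_E,\qquad \mathrm{covol}(\cL)=|w_E|\,\Omega_E/2 .
\end{equation}

Our only working assumption concerns the base field: \emph{$F$ is a real abelian field of $2$-power degree.} Let $\Q_\infty=\bigcup\Q_n$ be the cyclotomic $\Z_2$-extension and $F_\infty=F\Q_\infty$. Then $\Gal(F_\infty/\Q)=\Delta\times\Gamma$. Here $\Delta$ is a finite $2$-group, and $\Gamma\simeq\Gal(\Q_\infty/\Q)$ is generated by the image $\gamma_0$ of $5\in\Z_2^\times\subset\widehat\Z^\times$. Put
\[
\Lambda=\Z_2[[\Gamma]],\qquad R=\Lambda[\Delta],\qquad \Lbar=\Lambda/2,\qquad \kk=\mathrm{Frac}(\Lbar).
\]
The ring $R$ is local. It has a unique height one prime $\fP$ containing $2$, with residue field $\kk$. Let $Q$ be its total quotient ring.

Let $S$ be a finite set of primes containing those which divide $2N$ or ramify in $F$. Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$, and let $\sigma_g\in R^\times$ be the image of $g\in G_S$. We let $g$ act on $\T=T\otimes R$ by $g\otimes\sigma_g^{-1}$. Then $\HH^i_S=\HH^i(G_S,\T)$ is the Iwasawa cohomology of $T$ over $F_\infty$. Since $\HH^0(G_S,\T/2)=0$, the module $\HH^1_S$ has no $2$-torsion.

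We write $L_S$ for $L$-functions without their Euler factors at $S$. For odd $\ell$ unramified in $F$ we put
\[
P_\ell=1-a_\ell\ell^{-1}\sigma_\ell^{-1}+\epsilon_\ell\ell^{-1}\sigma_\ell^{-2}\in R\smallsetminus\fP ,
\]
where $\epsilon_\ell=0$ if $\ell\mid N$ and $\epsilon_\ell=1$ otherwise.

\begin{thm}[{\cite[Theorems 12.4 and 12.5]{Kato}; see \S\ref{ss:twists}}]\label{thm:kato}\leavevmode
\begin{enumerate}
\item $\HH^2_S$ is $\Lambda$-torsion, and $\HH^1_S[1/2]$ is free of rank one over $R[1/2]$.
\item There is a unique $\z_{F,S}\in\HH^1_S[1/2]$ with the following property. For each number field $K\subset F_\infty$, its image $z_K\in\HH^1(K,T)[1/2]$ satisfies $\exp^*(z_K)=s_K\,\omega_E$, where $s_K\in K$ and
\begin{equation}\label{eq:interp}
\sum_{\sigma\in\Gal(K/\Q)}\chi(\sigma)\,\sigma(s_K)=\frac{L_S(E,\chi,1)}{\Omega_E}
\end{equation}
for all characters $\chi$ of $\Gal(K/\Q)$. This element generates $\HH^1_S\otimes_RQ$.
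\item For each height one prime $\fp\neq\fP$ of $R$,
\[
\len\HH^2_{S,\fp}\leq\len\bigl(\HH^1_{S,\fp}/R_\fp\z_{F,S}\bigr)+\len\HH^2(\Q_2,\T)_\fp .
\]
\end{enumerate}
\end{thm}

\subsection{The main conjecture \`a la Kato for $p=2$}
The real place has to be taken into account. Let $A$ be a finite or profinite $2$-primary $G_S$-module, and let $A^-$ be a closed subgroup with $(\iota-1)A\subset A^-\subset A^{\iota=-1}$. Let $C(A,A^-)$ be the complex of normalized continuous cochains $\phi$ of $G_S$ in $A$ such that
\[
\phi(\iota)\in A^-\ \text{ in degree }1,\qquad \phi(\iota,\dots,\iota)=0\ \text{ in degrees }\geq2 .
\]
The map $\HH^i(G_S,A)\to\HH^i(\R,A)$ is surjective for $i=2$ and bijective for $i\geq3$. So $C(A,A^-)$ has no cohomology above degree $2$, its $\HH^0$ is $A^{G_S}$, and
\begin{multline}\label{eq:les}
0\to\HH^1(C(A,A^-))\to\HH^1(G_S,A)\to A^{\iota=-1}/A^-\\
\to\HH^2(C(A,A^-))\to\HH^2(G_S,A)\to\HH^2(\R,A)\to0
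\end{multline}
is exact. For finite $A$, Tate's Euler characteristic formula becomes
\begin{equation}\label{eq:euler}
\prod_i\#\HH^i(C(A,A^-))^{(-1)^i}=(\#A^-)^{-1}.
\end{equation}

Put $C=C(\T,T^-\otimes R)$. The functor $M\mapsto C(T\otimes M,T^-\otimes M)$ is exact on finitely generated $R$-modules and equals $C\otimes_RM$ (cf.\ \cite[\S\S3.4, 4.2]{Nek}). Hence $C$ is a perfect complex of flat $R$-modules, and its formation commutes with passage to quotients of $R$. We have
\[
\HH^0(C)=0,\qquad \HH^1(C)=\HH^1_S,\qquad \HH^2(C)=\ker\bigl(\HH^2_S\to\HH^2(\R,\T)\bigr).
\]
By Theorem \ref{thm:kato}.(1), $\det_R^{-1}C$ is a free $R$-submodule of rank one of $\HH^1_S\otimes_RQ$.

\begin{conj}[Kato's main conjecture over $F_\infty$]\label{conj}
$R\,\z_{F,S}=\det_R^{-1}C$.
\end{conj}

To compare this with \cite{KN}, take $F=\Q$ and put
\[
\mathbb{H}^i(T)=\varprojlim_n\HH^i_{\text{\'et}}(\cO_{\Q_n}[1/2],j_*T),\qquad
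\z_{\mathrm{Kato}}=c_\infty\prod_{\ell\in S\smallsetminus\{2\}}P_\ell^{-1}\cdot\z_{\Q,S}.
\]
Thus $\z_{\mathrm{Kato}}$ is the primitive zeta element for the least positive real period. In the quotient $\mathbb{H}^1(T)/\Lambda\z_{\mathrm{Kato}}$ below, $\mathbb{H}^1(T)$ is replaced by its reflexive hull, in which it has finite index.

\subsection{Main theorems}

\begin{thm}[One divisibility]\label{thm:div}
For every $E$ and $F$, the module $\HH^2(C)$ is finitely generated over $\Z_2$, and $\z_{F,S}\in\det_R^{-1}C$.
\end{thm}

\begin{thm}[The main conjecture]\label{thm:main}
Conjecture \ref{conj} holds for every elliptic curve $E/\Q$ and every real abelian field $F$ of $2$-power degree. In particular,
\[
\mathrm{char}_\Lambda\bigl(\mathbb{H}^1(T)/\Lambda\z_{\mathrm{Kato}}\bigr)=\mathrm{char}_\Lambda\bigl(\mathbb{H}^2(T)\bigr),
\]
and the $\mu$-invariant of this ideal is $\ord_2(c_\infty)$.
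\end{thm}

If $L(E/F,1)\neq0$, then $E(F)$ and $\Sha(E/F)[2^\infty]$ are finite \cite[Corollary 14.3]{Kato}. In this case put
\[
\Sha_{\mathrm{an}}(E/F)=\frac{L(E/F,1)\,\sqrt{d_F}\;(\#E(F))^2}{\Omega_E^{[F:\Q]}\,\prod_{v\nmid\infty}c_v\,|\omega_E/\omega_v|_v}\in\Q^\times .
\]
Here $d_F$ is the discriminant of $F$, $c_v$ is the Tamagawa number, and $\omega_v$ is a N\'eron differential over $F_v$.

\begin{thm}[The $2$-part of the BSD formula]\label{thm:bsd}
Let $F$ be a real abelian field of $2$-power degree with $L(E/F,1)\neq0$. Then
\[
\ord_2\#\Sha(E/F)[2^\infty]=\ord_2\Sha_{\mathrm{an}}(E/F).
\]
\end{thm}

Theorems \ref{thm:main} and \ref{thm:bsd} use the rank zero case of the main result of a recent preprint. It is the only unpublished input in our proofs.

\begin{thm}[\cite{OAI}]\label{thm:oai}
If $E'/\Q$ is an elliptic curve with $L(E',1)\neq0$, then $\ord_2\#\Sha(E'/\Q)[2^\infty]=\ord_2\Sha_{\mathrm{an}}(E'/\Q)$.
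\end{thm}

\begin{rem}\label{rem:main}\leavevmode
\begin{enumerate}
\item Without Theorem \ref{thm:oai} we obtain a numerical criterion in the spirit of \cite{KN}. Suppose that some quadratic twist $E^{(d)}$ with $d>0$ has $L(E^{(d)},1)\neq0$ and $\ord_2\Sha_{\mathrm{an}}(E^{(d)}/\Q)=0$. Then Conjecture \ref{conj} holds for $E$ and all $F$.
\item By Theorem \ref{thm:div}, the fine $2^\infty$-Selmer group of $E$ over $F_\infty$ is cofinitely generated over $\Z_2$.
\item Kato's own formulation \cite[Conjecture 12.10]{Kato} is over $\Q(\mu_{2^\infty})$ and omits the prime ideal containing $2$. It follows from Theorem \ref{thm:main} for $E$ and $E^{(-1)}$.
\item We do not treat the equivariant conjecture for imaginary $F$, nor for fields whose degree is not a power of $2$.
\end{enumerate}
\end{rem}

We prove the equality by moving it along a congruence modulo $2$, from a curve $E'$ of analytic rank zero to $E$. This strategy is due to Greenberg--Vatsal \cite{GV}, and it was applied to zeta elements in \cite{KLP,Nak}. Positive quadratic twists of $E$ do not suffice in general, because they may all have root number $-1$. For other curves $E'$ one would normally appeal to mod $2$ multiplicity one, which can fail. We use instead Honda's theorem and the unbounded denominators theorem \cite{CDT}, which also underlie \cite{CLN}. The passage to general $F$ by localization at $\fP$ follows Burns--Greither \cite{BG}.

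\section{Computing the period lattices}\label{sec:lattice}
In this section we prove a congruence and a non-vanishing result for modular symbols modulo $2$. We assume throughout the section that $E$ has additive reduction at $2$. We call $E$ \textbf{normalized} if, in addition, $\cL$ has the largest covolume among the N\'eron lattices in the isogeny class.

\subsection{Formal groups and bounded denominators}
Choose a global minimal equation
\[
y^2+\mathsf a_1xy+\mathsf a_3y=x^3+\mathsf a_2x^2+\mathsf a_4x+\mathsf a_6
\]
with all $\mathsf a_i$ even. It can be written $(y+(\mathsf a_1x+\mathsf a_3)/2)^2=h(x)$ with $h\in\Z[x]$ monic. Let $t=-x/y$ be the parameter of the formal group $\widehat E$, and put
\[
\lambda(z)=\sum_{n\geq1}\frac{a_n}{n}q^n,\qquad q=e^{2\pi iz}.
\]
Honda's theorem \cite[Theorem 9]{Honda} says that $\exp_E(\lambda)\in q\Z[[q]]$. As $a_n=0$ for even $n$, we have $\lambda\in q+q^2\Z_2[[q]]$. Hence
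\begin{equation}\label{eq:Ga}
\log_E:\widehat E\xrightarrow{\ \sim\ }\widehat{\mathbb G}_a\quad\text{over }\Z_2 .
\end{equation}

\begin{lem}\label{lem:ubd}
Let $\Gamma'\subset\Gamma_1(M)$ be a subgroup of finite index containing all unipotent elements of $\Gamma_1(M)$. Let $\Phi$ be a meromorphic modular function for $\Gamma'$ with expansion in $\Z[[q]]$. Then $\Phi$ is invariant under $\Gamma_1(M)$.
\end{lem}
\begin{proof}
The function $\Phi$ is algebraic over $\mathbb{C}(j)$ and has rational coefficients, so it is algebraic over $\Q(j)$. Hence $P(j)\Phi$ is holomorphic on the upper half plane for some non-zero $P\in\Z[X]$. By \cite[Theorem 1.0.1]{CDT}, a modular function for a finite index subgroup which is holomorphic on the upper half plane and has integer coefficients is invariant under a congruence subgroup. So the stabilizer of $\Phi$ is a congruence subgroup. Its cusp widths divide $M$, so it contains $\Gamma(M)$ by Wohlfahrt's theorem \cite{Wo}. It also contains $\mat1101$.
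\end{proof}

\begin{cor}[\cite{CLN}]\label{cor:stevens}
For $\gamma\in\Gamma_1(N)$, the period $\lambda(\gamma z)-\lambda(z)$ lies in $\cL$.
\end{cor}
\begin{proof}
By modularity this holds on a subgroup of finite index. That subgroup contains the unipotent elements, whose periods vanish. Apply Lemma \ref{lem:ubd} to the functions $-x/y$ and $-1/y$ evaluated at $\lambda(z)\in\mathbb{C}/\cL$.
\end{proof}

\subsection{Neighbors}
\begin{defn}
A \textbf{neighbor} of $E$ is an elliptic curve $E'/\Q$ with additive reduction at $2$, together with a Galois isomorphism $\theta:E[2]\to E'[2]$, such that the following conditions hold.
\begin{enumerate}
\item[(N1)] $\theta(w_E/2)=w_{E'}/2$.
\item[(N2)] $E'$ has a minimal equation over $\Z_2$ for which $\mathsf a_i'\equiv\mathsf a_i \pmod 8$ for all $i$, $\log_{E'}\equiv\log_E\pmod{2\Z_2[[t]]}$, and $x(\theta e)\equiv x(e)\pmod{8\overline\Z_2}$ for all non-zero $e\in E[2](\overline\Q_2)$.
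\end{enumerate}
\end{defn}
We mark the objects attached to $E'$ with a prime.

\begin{lem}\label{lem:neighbor}
$E$ has a neighbor $E'$ with $L(E',1)\neq0$.
\end{lem}
\begin{proof}
Let $\mathcal A=\Q[x]/(h)$ and let $\vartheta_0\in\mathcal A$ be the class of $x$. For $\vartheta\in\mathcal A$ with separable characteristic polynomial $h_\vartheta$, let $E_\vartheta$ be the curve
\[
(y+(\mathsf a_1x+\mathsf a_3)/2)^2=h_\vartheta(x).
\]
Matching the roots gives a Galois isomorphism $\theta:E[2]\to E_\vartheta[2]$.

The point $w_E/2$ corresponds to the least real root of $h$. So (N1) holds when $\vartheta$ is close to $\vartheta_0$ in $\mathcal A\otimes\R$. Minimality and additive reduction at $2$ are open conditions. The coefficient of $t^n$ in the logarithm is $1/n$ times an integral polynomial of weight $n-1$ in the $\mathsf a_i$. When the $\mathsf a_i$ are even, its valuation is at least $(n-1)/6-\ord_2(n)$. So only finitely many coefficients matter modulo $2$, and (N2) holds when $\vartheta$ is close to $\vartheta_0$ in $\mathcal A\otimes\Q_2$.

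Let $\ell_0$ be an odd prime which splits completely in $\mathcal A$. By weak approximation, choose $\vartheta$ close to $\vartheta_0$ at $2$ and $\infty$, and close to $(0,\ell_0,1)\in\Q_{\ell_0}^3$. Then $E_\vartheta$ has multiplicative reduction at $\ell_0$.

Consider the positive fundamental discriminants $d$ prime to $\ell_0$ which are squares at all other bad primes of $E_\vartheta$. The root number of $E_\vartheta^{(d)}$ is that of $E_\vartheta$ times $(\frac d{\ell_0})$, so it can be made $+1$. Whenever local conditions at finitely many places allow the sign $+1$, some quadratic twist satisfying them has non-zero central value \cite[Theorem B]{FH}. Thus $L(E_\vartheta^{(d)},1)\neq0$ for some such $d$. After multiplication by a rational square, $d$ is close to $1$ at $2$ and $\infty$. Take $E'=E_{d\vartheta}\simeq E_\vartheta^{(d)}$.
\end{proof}

\subsection{A congruence of periods}
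Fix a neighbor $E'$, possibly $E$ itself. Let $D$ be the product of the odd primes dividing $NN'$, and let $M_1=NN'D^2$. With $V_\ell\lambda(z)=\lambda(\ell z)$, put
\[
\lambda_1=\prod_{\ell\mid D}(\ell-a_\ell V_\ell+\epsilon_\ell V_\ell^2)\,\lambda=D\sum_{(n,2D)=1}\frac{a_n}{n}q^n .
\]
Then $\exp_E(\lambda_1)\in q\Z[[q]]$, since $\lambda_1$ is an integral combination of the series $\lambda(q^m)$. By Corollary \ref{cor:stevens}, the periods of $\lambda_1$ give a homomorphism $\varpi:\Gamma_1(M_1)\to\cL$. The same holds for $E'$. As $a_n\equiv a_n'\pmod 2$ for $(n,2D)=1$, we have
\begin{equation}\label{eq:cong}
\lambda_1\equiv\lambda_1'\pmod{2\Z_2[[q]]}.
\end{equation}

\begin{prop}\label{prop:cong}
$\theta(\varpi(\gamma)/2)=\varpi'(\gamma)/2$ in $E'[2]$ for all $\gamma\in\Gamma_1(M_1)$.
\end{prop}
\begin{proof}
For $0\neq e\in E[2]$ let $g_e=t^2(x-x(e))$. This is a rational function on $E$ with expansion in $1+t\overline\Z[[t]]$. Define $g'_{\theta e}$ likewise, from a global minimal equation of $E'$ with even coefficients.

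The function $x-x(e)$ has a meromorphic square root on $\mathbb C$. Translation by $w\in\cL$ multiplies this root by the Weil pairing $\langle e,w/2\rangle$. Therefore
\[
\Phi_e(z)=\bigl(g_e(\lambda_1(z))\,g'_{\theta e}(\lambda'_1(z))\bigr)^{1/2}=1+O(q)
\]
is a meromorphic modular function on which $\Gamma_1(M_1)$ acts by the character
\[
\chi_e(\gamma)=\langle e,\varpi(\gamma)/2\rangle\,\langle\theta e,\varpi'(\gamma)/2\rangle .
\]
This character is trivial on unipotent elements. We must show that $\chi_e=1$ for all $e$.

We claim that $\Phi_e\in\overline\Z[[q]]$. Away from $2$ this follows from the binomial series. Fix a place above $2$, let $\cO$ be the ring of integers of $\Q_2(E[2])$, and put $\mathcal K=\mathrm{Frac}(\cO[[q]])$. Since $\cO[[q]]$ is normal, it suffices to show that $\Phi_e^2$ is a square in $\mathcal K$. Consider the Kummer homomorphisms
\[
\partial=x-x(e):E(\mathcal K)\to\mathcal K^\times/\mathcal K^{\times2},\qquad
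\partial'=x-x(\theta e):E'(\mathcal K)\to\mathcal K^\times/\mathcal K^{\times2}.
\]
They do not depend on the equations. We need $\partial(P)=\partial'(P')$, where $P=\exp_E(\lambda_1)$ and $P'=\exp_{E'}(\lambda_1')$.

Pass to the equation for $E'$ in (N2). This multiplies logarithms by a unit of $\Z_2$, so it preserves \eqref{eq:cong}. Let $t_0\in q\Z_2[[q]]$ be the parameter of $P'$, and let $P_0$ be the point of $\widehat E$ with parameter $t_0$. By (N2) and \eqref{eq:cong},
\[
\log_E(P_0)\equiv\log_{E'}(P')\equiv\log_E(P)\pmod 2 .
\]
By \eqref{eq:Ga}, $P-P_0$ is divisible by $2$, so $\partial(P)=\partial(P_0)$.

Next, $t^2x(t)$ has coefficients in $\Z[\mathsf a_1,\dots,\mathsf a_6]$. So (N2) shows that $g_e(t_0)/g'_{\theta e}(t_0)$ lies in $1+8q\cO[[q]]$ and is a square. Thus $\partial(P_0)=\partial'(P')$, which proves the claim.

As $\theta$ is Galois equivariant, the series $\sum_ex(e)^i\Phi_e$ lie in $\Z[[q]]$ for $i=0,1,2$. By Lemma \ref{lem:ubd} they are invariant under $\Gamma_1(M_1)$. The $x(e)$ are distinct, so each $\Phi_e$ is invariant.
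\end{proof}

Kato's classes live on open modular curves, so we also need to control the cusps. Fix a prime $\ell_1\equiv1\pmod{M_1}$ and put
\[
M=M_1\ell_1,\qquad \lambda_2(z)=\lambda_1(z)-\lambda_1(\ell_1z).
\]
Then $d\lambda_2$ is a cusp form on $\Gamma_0(M)$, with Hecke eigenvalues $a_n$ for $(n,M)=1$. We extend $\lambda_1$ and $\lambda_2$ to the cusps by integrating from $\infty$.

\begin{cor}\label{cor:param}\leavevmode
\begin{enumerate}
\item For all $r\in\mathbb P^1(\Q)$ we have $\lambda_2(r)\in\cL$, $\lambda_2'(r)\in\cL'$ and $\theta(\lambda_2(r)/2)=\lambda_2'(r)/2$. In particular, $\lambda_2$ and $\lambda_2'$ define $\Q$-morphisms $\psi:X_0(M)\to E$ and $\psi':X_0(M)\to E'$ which send all cusps to $0$.
\item If $E$ is normalized, the periods of $\lambda_2$ on $\Gamma_1(M)$ have odd index in $\cL$, and those of $\lambda_2'$ have odd index in $\cL'$.
\end{enumerate}
\end{cor}
\begin{proof}
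(1) The cusps $r$ and $\ell_1r$ are represented by primitive vectors which are congruent modulo $M_1$. So $r=\gamma(\ell_1r)$ for some $\gamma\in\Gamma(M_1)$. Then $\lambda_2(r)=\varpi(\gamma)$ and $\lambda_2'(r)=\varpi'(\gamma)$, and Proposition \ref{prop:cong} applies. The morphisms are defined over $\Q$ because their $q$-expansions are rational.

(2) Use the model of $X_1(M)$ classifying embeddings of $\mu_M$. It is smooth over $\Z$ along the cusp $\infty$, with parameter $q$. Suppose that the index in $\cL$ is even. Then $X_1(M)\to E$ factors over $\Q$ through an isogeny $\pi:E_1\to E$ of degree $2^s>1$.

Write $\pi^*\omega_E=u\,\omega_{E_1}$, so that $u$ is an integer dividing $2^s$. The pullback of $\omega_{E_1}$ to $X_1(M)$ is $u^{-1}(Dq+\cdots)\,dq/q$. It is integral by the N\'eron mapping property, as in \cite[Proposition 2]{Ed}. Since $D$ is odd, $u=\pm1$. So the N\'eron lattice of $E_1$ is a proper sublattice of $\cL$, which contradicts the choice of $E$. The assertion for $\lambda_2'$ now follows from (1).
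\end{proof}

\subsection{Modular symbols with $2$-power denominators}
The next lemma is an elementary variant of arguments of Pa\v sk\=unas \cite{Pa} on restricting mod $p$ representations of $\mathrm{GL}_2$ to a Borel subgroup.

\begin{lem}\label{lem:generation}
Let $\phi:\mathbb P^1(\Q)\to\F_2$ be a function such that $\phi\circ\gamma-\phi$ is constant for each $\gamma\in\Gamma_0(M)$. If $\phi$ is constant on $\Z[1/2]$, then it is constant on the orbit $\Gamma_1(M)\cdot0$.
\end{lem}
\begin{proof}
Let $m$ be the odd part of $M$. Let $\cG$ be the group of $\mat abcd\in\mathrm{GL}_2^+(\Z[1/2])$ with $c\equiv0$ and $d\in\pm2^\Z$ modulo $m$. Let $\cB$ and $\cB^-$ be its upper and lower triangular subgroups.

By \cite{Va,Li}, the matrices in $\mathrm{SL}_2(\Z[1/2])$ congruent to $\mat1*01$ modulo $m$ are generated by the upper and lower unipotent ones among them. Hence $\cB$ and $\cB^-$ generate $\cG$. Put $\cG_j=\cG\cap\Gamma_0(2^j)$. Then $\cG=\cG_0\cB$.

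Consider functions $\cG\cdot0\to\F_2$ modulo constants. Let $\cN$ be the space of those which are constant on $\cB\cdot0=\Z[1/2]$. It is stable under composition with $\cB$. Let $\cN_j$ be the set of elements of $\cN$ fixed by $\cG_j$. It is finite, because $\cG_j$ is finitely generated and has finitely many orbits on the cusps. It suffices to show that every $\cN_j$ is zero.

We first note that
\begin{equation}\label{eq:star}
\text{if $\phi\circ k\in\cN$ for all $k\in\cG_0$, then $\phi=0$.}
\end{equation}
Indeed, in this case $\phi\circ g\in\cN$ for all $g\in\cG$. So $g\mapsto\phi(g\cdot0)$ is right invariant under $\cB$. It is also right invariant under $\cB^-$, and hence constant. In particular $\cN_0=0$.

Suppose that $j\geq1$ is minimal with $\cN_j\neq0$. For $\phi\in\cN_j$, the function $\phi_*(r)=\phi(r/2)$ lies in $\cN$ and is fixed by
\[
J=\left\{\mat abcd\in\cG_{j-1}:b\text{ even}\right\}.
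\]
Put $u=\mat1101$ and $U\phi=\phi_*+\phi_*\circ u$. If $U\phi=0$, then $\phi_*$ is fixed by $\langle J,u\rangle=\cG_{j-1}$, so $\phi=0$. Thus $U$ is injective on $\cN_j$.

If $j\geq2$, then $\cG_{j-1}=J\sqcup Ju$ and $U\cN_j\subset\cN_{j-1}=0$, which is impossible. So $j=1$. Now $1$ and $u$ represent the cosets of $J\cap\cG_1$ in $\cG_1$, so $U$ preserves $\cN_1$. It is therefore bijective on $\cN_1$.

Let $\phi\in\cN_1$ and $n\geq1$. For some $\phi_n\in\cN_1$ we have
\[
\phi=U^n\phi_n=\sum_{0\leq i<2^n}\phi_n\circ\mat1i0{2^n}.
\]
Let $k=\mat abcd\in\cG_0$ with $c$ odd. Write $\mat1i0{2^n}k=k_i\beta_i$ with $k_i\in\cG_0$ and $\beta_i\in\cB$. The first column of this product is $(a+ic,2^nc)$. If $2^n\nmid a+ic$, then $k_i\in\cG_1$ and $\phi_n\circ k_i\beta_i\in\cN$.

For the one remaining $i$ we may take $\beta_i=\mat{2^n}*01$. The class of $\phi_n\circ k_i$ is fixed by $u^2$, so this function has period $4$. It follows that the restriction of $\phi\circ k$ to $\Z[1/2]$ has period $2^{2-n}$. As $n$ is arbitrary, $\phi\circ k\in\cN$. By \eqref{eq:star} we get $\cN_1=0$, a contradiction.
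\end{proof}

\section{The main conjecture: one divisibility}
Here we prove Theorem \ref{thm:div}. The curve $E$ is again arbitrary.

\subsection{First reductions}
Choose a basis $\mathbf b$ of $\det_R^{-1}C$ and write
\[
\z_{F,S}=\alpha_F\,\mathbf b .
\]
Then $\alpha_F\in Q^\times$ is well defined modulo $R^\times$. We want to show that $\alpha_F\in R$, and later that $\alpha_F\in R^\times$. For a height one prime $\fp\neq\fP$, the ring $R_\fp$ is a discrete valuation ring and
\begin{equation}\label{eq:ord}
\ord_\fp\alpha_F=\len\bigl(\HH^1_{S,\fp}/R_\fp\z_{F,S}\bigr)-\len\HH^2_{S,\fp}.
\end{equation}

\begin{lem}\label{lem:reductions}
The following statements hold, with $\alpha_F$ taken modulo $R^\times$.
\begin{enumerate}
\item $\alpha_F$ and $\HH^2(C\otimes_R\kk)$ are independent of $S$.
\item If $F\subset F_1$, then $\alpha_{F_1}$ projects to $\alpha_F$.
\item Let $\sqrt d\in F_\infty$, with quadratic character $\chi_d$. The automorphism $\sigma\mapsto\chi_d(\sigma)\sigma$ of $R$ carries $C$ and $\alpha_F$ for $E$ to $C$ and $\alpha_F$ for $E^{(d)}$.
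\item $\alpha_F$ is an isogeny invariant.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Adding a prime $\ell$ to $S$ multiplies $\z_{F,S}$ by $P_\ell$. The cone of the map between the two complexes is $[\T(-1)\xrightarrow{1-\Fr_\ell}\T(-1)]$, in degrees $1$ and $2$. Its differential has determinant $P_\ell\notin\fP$.

(2) This follows from base change for $C$ and the uniqueness of $\z_{F,S}$.

(3) Over $\Q(\sqrt d)\subset\R$ the two curves are isomorphic, and $\omega_E/\Omega_E$ corresponds to $\pm\omega_{E^{(d)}}/\Omega_{E^{(d)}}$. By \eqref{eq:interp}, the zeta elements correspond up to sign.

(4) It suffices to treat an isogeny $\pi:E\to E_1$ of prime degree. On homology write $\pi_*w_E=\pm n\,w_{E_1}$. By \eqref{eq:periods}, $\pi_*(\omega_E/\Omega_E)=\pm n\,\omega_{E_1}/\Omega_{E_1}$. So $\pi_*\z_{F,S}$ is $\pm n$ times the zeta element of $E_1$. This settles the case of odd degree.

If the degree is $2$, the cone of $C\to C_1$ is $C(R/2,A^-)$, where $A^-=0$ if $n=1$ and $A^-=R/2$ if $n=2$. This cone is perfect over $R/2$. By \eqref{eq:euler} at the residue field, its Euler characteristic is $-\ord_2(n)$. Hence $\pi_*\det^{-1}C=n\det^{-1}C_1$, as required.
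\end{proof}

At least one of $E$ and $E^{(2)}$ has additive reduction at $2$, and $\sqrt2\in\Q_\infty$. So \emph{in proving a statement about $\alpha_F$, we may assume that $E$ is normalized.}

\subsection{Kato's Euler system and modular symbols}
Let $E$ be normalized, let $E'$ be a neighbor, and keep the notation of \S\ref{sec:lattice}. Let $S$ contain the primes dividing $M$. Choose an integer $c>1$ with $c\equiv1\pmod M$ which is prime to $6$ and to $S$, and put
\[
\nu=(c^2-c\,\sigma_c)^2\in R\smallsetminus\fP .
\]
The next proposition is deduced from Corollary \ref{cor:param} in \S\ref{ss:classes}.

\begin{prop}\label{prop:integral}
The classes $\nu\z_{F,S}$ and $\nu\z'_{F,S}$ lie in $\HH^1(G_S,\T)$ and $\HH^1(G_S,\T')$. Their reductions modulo $2$ correspond under $\theta$.
\end{prop}

Put $A=E[2]\otimes\Lbar$. This is $\T/2$ for $F=\Q$.

\begin{prop}\label{prop:nonzero}
If $E$ is normalized and $E(\Q)[2]=0$, then $\nu\z_{\Q,S}$ has non-zero image in $\HH^1(G_S,A)\otimes\kk$.
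\end{prop}
\begin{proof}
Since $E(\Q)[2]=0$, the module $\HH^1(G_S,A)$ is torsion-free over $\Lbar$. So is its submodule $\HH^1_S/2$. Consequently, if $z\in\HH^1_S[1/2]$ and $\beta z\in2\HH^1_S$ for some $\beta\in\Lambda\smallsetminus2\Lambda$, then $z\in2\HH^1_S$.

Let $S_1$ be the set of primes dividing $2D$. We have $\z_{\Q,S}=\prod_{\ell\in S\smallsetminus S_1}P_\ell\cdot\z_{\Q,S_1}$. If the proposition fails, it follows that $\z_{\Q,S_1}\in2\HH^1_S$.

Let $n\geq2$, $\zeta=e^{2\pi i/2^n}$ and $K=\Q(\zeta)\cap\R$. Let $z_K$ and $s_K$ be attached to $\z_{\Q,S_1}$. Fourier inversion of \eqref{eq:interp} gives
\[
\Tr_{\Q(\zeta)/\Q}(s_K\zeta^a)=\frac{2\,\mathrm{Re}\,\lambda_1(a/2^n)}{D\,\Omega_E}\qquad(a\in\Z).
\]
By \eqref{eq:Ga}, some point of $E(\Q_2(\zeta))$ has logarithm $\zeta^a-\zeta^{\ell_1a}$. (Points with prescribed logarithms are used in this way in \cite{Kob}.) Up to sign, its local Tate pairing with $z_K$ is
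\[
\Tr_{\Q(\zeta)/\Q}\bigl(s_K(\zeta^a-\zeta^{\ell_1a})\bigr)=\frac{2\,\mathrm{Re}\,\lambda_2(a/2^n)}{D\,\Omega_E}.
\]
This number therefore lies in $2\Z_2$.

Thus $\phi(r)=2\,\mathrm{Re}\,\lambda_2(r)/\Omega_E\bmod2$ vanishes on $\Z[1/2]$. By Lemma \ref{lem:generation}, $2\,\mathrm{Re}(w)/\Omega_E$ is even for every period $w$ of $\lambda_2$ on $\Gamma_1(M)$. This contradicts \eqref{eq:periods} and Corollary \ref{cor:param}.(2).
\end{proof}

\subsection{Kolyvagin derivatives and the $\mu$-invariant}

\begin{prop}\label{prop:mu}
$\HH^2(C\otimes_R\kk)=0$ for every $E$.
\end{prop}
\begin{proof}
The complex $C\otimes_R\kk$ does not depend on $F$, so we take $F=\Q$. Put $A^*=\mathrm{Hom}_{\Lbar}(A,\Lbar)$. By the Weil pairing, this is $E[2]\otimes\Lbar$ with $g$ acting by $g\otimes\sigma_g$. Let $\mathfrak l=T^-/2\subset E[2]$, an isotropic line.

Suppose that $\HH^2(C\otimes\kk)\neq0$. No prime $v$ splits completely in $\Q_\infty$, so $\HH^2(\Q_v,A\otimes\kk)=0$ for $v\in S$. By \eqref{eq:les} and Poitou--Tate duality, there is a non-zero class $y\in\HH^1(G_S,A^*\otimes\kk)$ which is locally trivial at each $v\in S$ and has $y(\iota)\in\mathfrak l\otimes\kk$. After scaling, $y$ is a cocycle in $A^*$ whose restrictions at $v\in S$ are coboundaries in $A^*$.

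Let $H\subset G_S$ be the subgroup fixing $\Q(E[2],\mu_{2^\infty})$. Choose $g_0\in G_S$ acting trivially on $E[2]$, with $\sigma_{g_0}\neq1$. It is central in $G_S/H$ and acts on $A\otimes\kk$ and $A^*\otimes\kk$ by scalars different from $1$. So restriction to $H$ is injective on $\HH^1$ for both modules. In particular $y|_H$ is a non-zero homomorphism.

\emph{Case 1: $\Q(E[2])$ is abelian over $\Q$.} The homomorphism $y|_H$ is everywhere unramified. Its image is stable under multiplication by $\sigma_{g_0}$, so it is an infinite $\F_2$-vector space. This contradicts the vanishing of the classical $\mu$-invariant of abelian fields \cite{FW}.

\emph{Case 2: $\Gal(\Q(E[2])/\Q)\simeq S_3$.} Every cyclic isogeny from $E$ has odd degree. By Lemma \ref{lem:reductions}.(1) and (3), we may assume from the start that $E$ is normalized and that $S$ contains the primes dividing $M$, where $E'=E$. Let $x:G_S\to A$ be a cocycle representing $\nu\z_{\Q,S}$ modulo $2$. By Proposition \ref{prop:nonzero}, $x|_H\neq0$.

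Let $\ell\notin S$ be a prime which does not divide $c$ and splits in $\Q(E[2],\mu_4)$. Put $L=\Q(\sqrt\ell)$, and let $\chi$ be its character with values in $\F_2$. Put $\eta=\sigma_\ell^{-1}-1\in\Lbar$. Then $\eta\neq0$ and $P_\ell\equiv\eta^2\pmod2$.

For the field $L$, the module $\T/2$ is $A\oplus\varepsilon A$, where $\varepsilon^2=0$ and $g$ acts by $(1+\chi(g)\varepsilon)g$. By Proposition \ref{prop:integral}, the class $\nu\z_{L,S\cup\{\ell\}}$ is integral. It projects to $P_\ell\nu\z_{\Q,S}$, so its reduction is represented by a cocycle $\eta^2x+\varepsilon\kappa$. The cochain $\kappa$ satisfies
\begin{equation}\label{eq:kappa}
\kappa(gh)=\kappa(g)+g\kappa(h)+\chi(g)\,\eta^2\,gx(h).
\end{equation}
As the class lifts to characteristic zero, $\kappa(\iota)\in\mathfrak l\otimes\Lbar$.

Let $\tau$ generate the tame inertia at $\ell$. Then $x(\tau)=0$ and $\chi(\tau)=1$. Applying \eqref{eq:kappa} to the relation $\Fr_\ell\,\tau=\tau^\ell\,\Fr_\ell$ gives $\eta\,\kappa(\tau)=\eta^2x(\Fr_\ell)$. Hence
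\[
\kappa(\tau)=\eta\,x(\Fr_\ell).
\]

By \eqref{eq:kappa}, $\kappa$ is a cocycle modulo $\eta^2$. The local invariants of $\kappa\cup y$ in $\Lbar/\eta^2$ add up to zero. They vanish at $v\in S$ by the choice of $y$, and at $\infty$ because $\mathfrak l$ is isotropic. At the other primes $v\neq\ell$ both classes are unramified. The invariant at $\ell$ is $\langle\kappa(\tau),y(\Fr_\ell)\rangle$. Therefore
\[
\langle x(\Fr_\ell),y(\Fr_\ell)\rangle\in\eta\Lbar .
\]

By Chebotarev's theorem we may let $\Fr_\ell$ tend to any $g\in H$, and then $\eta\to0$. So $\langle x(g),y(g)\rangle=0$ on $H$. By polarization,
\[
\langle x(g),y(h)\rangle=\langle x(h),y(g)\rangle\qquad(g,h\in H).
\]
Replacing $g$ by $g_0gg_0^{-1}$ multiplies the left side by $\sigma_{g_0}^{-1}$ and the right side by $\sigma_{g_0}$. Hence both sides vanish. The $\kk$-spans of $x(H)$ and $y(H)$ are thus non-zero, $G_S$-stable and orthogonal. This contradicts the absolute irreducibility of $E[2]$.
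\end{proof}

\subsection{Proof of Theorem \ref{thm:div}}
By Proposition \ref{prop:mu} and Nakayama's lemma, $\HH^2(C)_\fP=0$. This is the first assertion. The complex $C\otimes\kk$ has cohomology only in degree $1$, so
\begin{equation}\label{eq:atP}
C_\fP\simeq R_\fP[-1],\qquad (\det\nolimits_R^{-1}C)_\fP=\HH^1_{S,\fP}.
\end{equation}
For the second assertion we may assume that $E$ is normalized. Then Proposition \ref{prop:integral} gives $\alpha_F\in R_\fP$. Since $R$ is free over $\Lambda$, an element of $Q$ lies in $R$ as soon as it is integral at every height one prime.

By local duality, $\HH^2(\Q_2,\T)=\T(-1)_{G_{\Q_2}}$. If $E$ has potentially good reduction at $2$, this group is finite by Imai's theorem \cite{Im}. Then \eqref{eq:ord} and Theorem \ref{thm:kato}.(3) show that $\alpha_F\in R$.

Suppose that $E$ has potentially multiplicative reduction at $2$. Then $T\otimes\Q_2$ is an extension of $\epsilon$ by $\epsilon(1)$, for a character $\epsilon$ of $G_{\Q_2}$ with $\epsilon^2=1$. It does not split over any abelian extension of $\Q_2$. Hence $\HH^2(\Q_2,\T)[1/2]=(R/\mathfrak a)[1/2]$, where
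\[
\mathfrak a=\bigl(\sigma_g-\epsilon(g)\chi_{\mathrm{cyc}}(g)^{-1}:g\in G_{\Q_2}\bigr).
\]
The previous argument now gives $\mathfrak a\,\alpha_F\subset R$. The ideal $\mathfrak a$ contains $\xi=\gamma_0\pm5^{-1}$, with a sign independent of $F$. It also contains $\varphi^2-1$, where $\varphi\in\Delta$ is a Frobenius at $2$ acting trivially on $\mu_{2^\infty}$. So $\xi\alpha_F\in R$, and its image $\beta_F$ in $R/\xi=\Z_2[\Delta]$ is fixed by $\varphi^2$.

Let $\ell$ be a prime factor of $2^{2^j}+1$. Let $F_1$ be the compositum of $F$ and the maximal real $2$-extension of $\Q$ in $\Q(\mu_\ell)$. In the corresponding group $\Delta_1$, the order of $\varphi$ is at least $2^j$. So the order of $\langle\varphi^2\rangle\cap\ker(\Delta_1\to\Delta)$ tends to infinity with $j$. This subgroup fixes $\beta_{F_1}$, so its order divides $\beta_F$ by Lemma \ref{lem:reductions}.(2). Hence $\beta_F=0$, which means that $\alpha_F\in R$. \qed

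\section{The $2$-part of the Birch and Swinnerton-Dyer formula in rank zero}
We now specialize $\alpha_F$ and finish the proofs. Write $a\sim b$ if $a/b\in\Z_2^\times$.

\begin{prop}\label{prop:descent}
Suppose that $L(E/F,1)\neq0$, and put $G=\Gal(F/\Q)$. Then
\[
\prod_{\chi\in\widehat G}\chi(\alpha_F)\sim\frac{\Sha_{\mathrm{an}}(E/F)}{\#\Sha(E/F)[2^\infty]}.
\]
\end{prop}
\begin{proof}
Put $C_F=C\otimes_R\Z_2[G]$ and $F_2=F\otimes\Q_2$. Let $S_F$ be the set of primes of $F$ above $S$. The Selmer group of $E/F$ is finite, so the Cassels--Poitou--Tate sequence reads
\begin{multline*}
0\to E(F)[2^\infty]\to\HH^1(C_F)\to\mathrm{Hom}(E(F_2),\Z_2)\to\Sha(E/F)[2^\infty]^\vee\\
\to\HH^2(C_F)\to\bigoplus_{v\in S_F}E(F_v)[2^\infty]^\vee\to E(F)[2^\infty]^\vee\to0 .
\end{multline*}
The real places do not occur in the sum, because $\HH^2(C_F)$ is the kernel of localization at those places.

Thus $\HH^2(C_F)$ is finite, and the relation $\z_{F,S}=\alpha_F\mathbf b$ specializes to $C_F$. Taking determinants over $\Z_2$, we obtain
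\[
\prod_\chi\chi(\alpha_F)\sim\frac{[\HH^1(C_F):\Z_2[G]z_F]}{\#\HH^2(C_F)}
\sim\frac{I\cdot(\#E(F))^2}{\#\Sha(E/F)[2^\infty]\,\prod_{v\in S_F}\#E(F_v)[2^\infty]} .
\]
Here $I$ is the index of the image of $\Z_2[G]z_F$ in $\mathrm{Hom}(E(F_2),\Z_2)$, and indices are understood in the generalized sense.

Up to sign, $z_F$ maps to $P\mapsto\Tr(s_F\log_EP)$. The group determinant and \eqref{eq:interp} give
\[
I\sim\frac{L_S(E/F,1)\sqrt{d_F}}{\Omega_E^{[F:\Q]}}\cdot[\cO_F\otimes\Z_2:\log_EE(F_2)].
\]
Finally,
\[
\int_{E(F_v)}|\omega_E|_v=c_v\,|\omega_E/\omega_v|_v\,L_v(E/F,1)^{-1}.
\]
Up to a $2$-adic unit, this volume equals $\#E(F_v)[2^\infty]$ for $v\nmid2$, and it equals $\#E(F_v)[2^\infty]/[\cO_{F_v}:\log_EE(F_v)]$ for $v\mid2$. Substituting these values gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:div}, $\alpha_F$ lies in the local ring $R$. By Lemma \ref{lem:reductions}, it suffices to show that $\alpha_\Q\in\Lambda^\times$ when $E$ is normalized.

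Choose a neighbor $E'$ as in Lemma \ref{lem:neighbor}, and let $S$ contain the primes dividing $M$. Theorem \ref{thm:div} gives $\alpha'_\Q\in\Lambda$. By Proposition \ref{prop:descent} and Theorem \ref{thm:oai}, its augmentation is a unit. Hence $\alpha'_\Q\in\Lambda^\times$.

By (N1), $\theta$ identifies the complexes $C/2$ and $C'/2$. So we may choose the bases $\mathbf b$ and $\mathbf b'$ to have the same image $\overline{\mathbf b}$ in $\det^{-1}_{\Lbar}(C/2)$. By \eqref{eq:atP}, the relations $\z_{\Q,S}=\alpha_\Q\mathbf b$ and $\z'_{\Q,S}=\alpha'_\Q\mathbf b'$ can be reduced modulo $\fP$. They become relations in the line
\[
\kk\,\overline{\mathbf b}=\HH^1(C\otimes\kk)\subset\HH^1(G_S,A\otimes\kk).
\]
The two zeta elements have the same reduction by Proposition \ref{prop:integral}. Therefore $\alpha_\Q\equiv\alpha_\Q'\pmod2$, and $\alpha_\Q$ is a unit. This proves Conjecture \ref{conj}.

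For $F=\Q$, the conjecture says that $\HH^1_S/\Lambda\z_{\Q,S}$ and $\HH^2(C)$ have the same length at each height one prime. Since $\HH^2(\R,\T)\simeq\Lambda/c_\infty$, we have $\mathrm{char}_\Lambda\HH^2_S=c_\infty\,\mathrm{char}_\Lambda\HH^2(C)$. Up to finite modules, the localization sequence gives $\mathbb H^1(T)=\HH^1_S$ and
\[
0\to\mathbb H^2(T)\to\HH^2_S\to\bigoplus_{\ell\in S\smallsetminus\{2\}}\HH^2(\Q_\ell,\T)\to0 .
\]
The term at $\ell$ has characteristic ideal $(P_\ell)$. This gives the stated equality. The value of $\mu$ follows from Theorem \ref{thm:div}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bsd}]
Since $\alpha_F$ is a unit, so is the left side in Proposition \ref{prop:descent}.
\end{proof}

\begin{proof}[Proof of Remark \ref{rem:main}.(1)]
By Proposition \ref{prop:descent}, the augmentation of $\alpha_\Q$ for $E^{(d)}$ has valuation at most $0$. By Theorem \ref{thm:div}, this $\alpha_\Q$ is a unit. Now apply Theorem \ref{thm:div} and Lemma \ref{lem:reductions}.(2),(3) over $F(\sqrt d)$.
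\end{proof}

\appendix
\section{The normalization of Kato's classes}

\subsection{Twists}\label{ss:twists}
We explain how Theorem \ref{thm:kato} follows from \cite{Kato}. For a newform $g$ of weight two and any prime $p$, Kato proves the following over $\Q(\mu_{p^\infty})$, after inverting $p$. (For CM forms see also \cite[\S15]{Kato} and \cite{BT}.)
\begin{itemize}
\item $\mathbf H^2$ is torsion and $\mathbf H^1$ is free of rank one (Theorem 12.4).
\item There are zeta elements in $\mathbf H^1$ whose dual exponentials give the values $L_{\{p\}}(g^*,\rho,1)$, for all characters $\rho$ of $p$-power conductor, up to a period depending only on $\rho(-1)$. They span a submodule $Z(g)$ with torsion quotient (Theorem 12.5.(1),(2)).
\item At each height one prime, the length of $\mathbf H^2$ is at most the sum of the lengths of $\mathbf H^1/Z(g)$ and of the local $\mathbf H^2$ at $p$ (Theorem 12.5.(3)).
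\end{itemize}

Extend scalars and decompose $R[1/2]$ according to the characters $\chi$ of $\Delta$. The component of $\T[1/2]$ at $\chi$ is the cyclotomic deformation of the representation of a newform $g$, namely a twist of the newform of $E$. Its $\mathbf D^0_{\mathrm{dR}}$ is spanned by $\omega_E$ times a Gauss sum.

Multiply the even part of the zeta element of $g$ by the Euler factors at $S\smallsetminus\{2\}$ and by a suitable non-zero constant. The result satisfies the corresponding component of \eqref{eq:interp}. Almost all of these $L$-values are non-zero \cite{Ro}. Since the cohomology has rank one, a class is determined by its dual exponentials. This gives uniqueness, and uniqueness shows that the sum of the components is defined over $\Q_2$.

Passing from $\mathbf H^2$ to $\HH^2_S$ multiplies the characteristic ideal by the same Euler factors. This gives Theorem \ref{thm:kato}.(3).

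\subsection{The integral classes}\label{ss:classes}
Let $Y=Y_1(M)$, and let $S$, $c$, $\nu$ be as in Proposition \ref{prop:integral}. Let $\xi\in\mathrm{SL}_2(\Z)$, and let $m$ have all its prime factors in $S$. Kato constructs classes
\[
Z_{\xi,m}={}_{c,c}z^{(2)}_{1,M,m}(2,1,1,\xi,S)\in\HH^1\bigl(\Z[1/2,\zeta_m],\HH^1(Y_{\overline\Q},\Z_2)(1)\bigr),
\]
compatible under corestriction in $m$ \cite[\S8]{Kato}. Their dual exponentials are forms $\omega_{\xi,m}$ on $Y\otimes\Q(\zeta_m)$ with at most simple poles at the cusps \cite[Theorem 9.6]{Kato}. For a character $\chi$ modulo $m$ and $\pm=\chi(-1)$, they satisfy \cite[Theorem 5.6]{Kato}
\begin{equation}\label{eq:kato56}
\sum_{b\in(\Z/m)^\times}\chi(b)\,\mathrm{per}(\sigma_b\,\omega_{\xi,m})^\pm
=(c^2-c\overline\chi(c))^2\,\Bigl(\sum_{(n,S)=1}\frac{\chi(n)T'(n)}{n^s}\Bigr)\Big|_{s=1}\delta_\xi^\pm .
\end{equation}
Here $\mathrm{per}$ is the Betti class of a form, $T'(n)$ is the dual Hecke operator, and $\pm$ is the projection to an eigenspace of $\iota$. The $\delta_\xi$ are the Manin symbols. They generate
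\[
\HH^1(Y(\mathbb C),\Z)\simeq\HH_1(X_1(M)(\mathbb C),\text{cusps};\Z).
\]

\begin{proof}[Proof of Proposition \ref{prop:integral}]
Regard $\psi$ as a map on $X_1(M)$. It sends all cusps to $0$. Restriction to $\psi^{-1}(E\smallsetminus0)$, followed by the trace, therefore defines
\[
\psi_*:\HH^1(Y)\to\HH^1(E\smallsetminus0)=\HH^1(E).
\]
This map is compatible with the integral Betti, integral \'etale and de Rham realizations. It sends the path from $r_1$ to $r_2$ to $\lambda_2(r_2)-\lambda_2(r_1)\in\cL$. Moreover $\psi_*T'(n)=a_n\psi_*$ for $(n,S)=1$. The same holds for $\psi'$.

By Corollary \ref{cor:param}, the maps $\psi_*$ and $\psi_*'$ from $\HH^1(Y_{\overline\Q},\Z_2)(1)$ to $T$ and $T'$ are surjective, and $\theta\psi_*\equiv\psi_*'\pmod2$. By (N1), we can therefore choose coefficients $n_\xi\equiv n'_\xi\pmod 2$ in $\Z_{(2)}$, almost all zero, with
\[
\psi_*\sum n_\xi\delta_\xi=w_E,\qquad \psi'_*\sum n'_\xi\delta_\xi=w_{E'} .
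\]
The systems $\psi_*\sum n_\xi Z_{\xi,m}$ and $\psi'_*\sum n'_\xi Z_{\xi,m}$ define classes $Z$ and $Z'$ in the Iwasawa cohomology of $T$ and $T'$ over $F_\infty(i)$. Their reductions modulo $2$ correspond under $\theta$.

By \eqref{eq:periods}, the Poincar\'e dual of $w_E$ is the functional $w\mapsto\pm2\,\mathrm{Re}(w)/\Omega_E$ on $\cL$. This equals $\pm(2/\Omega_E)\,\mathrm{per}(\omega_E)^+$. Apply $\psi_*$ to \eqref{eq:kato56}. With one sign independent of $\chi$, we get
\[
\sum_\sigma\chi(\sigma)\,\sigma\exp^*(Z)=
\begin{cases}
\pm2\,(c^2-c\overline\chi(c))^2\,\dfrac{L_S(E,\chi,1)}{\Omega_E}\,\omega_E&\text{if $\chi$ is even},\\[4pt]
0&\text{if $\chi$ is odd}.
\end{cases}
\]
Here $\sigma$ runs over $\Gal(K(i)/\Q)$, for any number field $K\subset F_\infty$.

By \eqref{eq:interp}, the restriction of $\pm\nu\z_{F,S}$ to $F_\infty(i)$ has the same values. The uniqueness in Theorem \ref{thm:kato}, applied to $E$ and to $E^{(-1)}$, shows that $Z=\pm\mathrm{res}(\nu\z_{F,S})$. In the same way, $Z'=\pm\mathrm{res}(\nu\z'_{F,S})$.

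Neither $\T$ nor $\T/2$ has non-zero invariants over $\Q(i)$. So the Iwasawa cohomology over $F_\infty(i)$ has no $2$-torsion. For the same reason, restriction identifies $\HH^1$ over $\Q$ with the $\Gal(\Q(i)/\Q)$-invariants of $\HH^1$ over $\Q(i)$, for both modules. The same is true for $\T'$. Both assertions of the proposition follow.
\end{proof}

\end{document}
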